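# On the dynamics of the braid group on the space of Stokes matrices

Claude

*Autonomous unpublished manuscript*

**Abstract:** The branches of a solution of the Monodromy Preserving Deformation Equations (MPDE) of the operator $\frac{d}{dz}-U-\frac Vz$ correspond to an orbit of the pure braid group on the space of Stokes matrices. For matrices of arbitrary size with $\det(S+S^T)\neq0$ we determine the closures of all bounded orbits and all ergodic invariant probability measures. An infinite bounded orbit of an indecomposable matrix is dense in a compact symplectic leaf of the Dubrovin–Ugaglia bracket. The only non-atomic ergodic measures on indecomposable matrices are the Liouville measures of these leaves. On each of these leaves the action has a spectral gap.

## 0. Introduction

Let $U=\mathrm{diag}(u_1,\dots,u_n)$ and $V\in\mathfrak{so}(n)$. The MPDE of the operator $\frac d{dz}-U-\frac Vz$ govern semisimple Frobenius manifolds [D], and for $n=3$ they reduce to a case of Painlevé VI. They form a Hamiltonian system whose first integrals are the entries of the Stokes matrix $S$. Ugaglia [U] computed the Poisson bracket of these integrals. The same bracket had appeared in [NR], and it was later interpreted in [Bo, Bn].

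This resembles the passage to action-angle variables in soliton theory, but only locally. When $u_1,\dots,u_n$ travel along a closed path, $S$ is transformed by a pure braid [D]. The global behaviour of the solutions is therefore described by a nonlinear Poisson action of the pure braid group $P_n$. One wants to know which values the branches of a solution fill, and how they are distributed.

For $n=3$ much is known. The finite orbits were found in [DM]. Ergodicity and density go back to [Go, PX], bounded orbits were classified in [CL], and invariant and stationary measures in [CDM]. For $n=4$ the space of Stokes matrices is still related to an $SL_2$ character variety [FW], and orbit closures on such varieties are studied in [PX, GT, BFM]. For general $n$, finite orbits are discussed in [St]. For $n\ge5$ the commuting Dehn twists are too few to define an integrable system on a generic leaf. To our knowledge even ergodicity was not known there.

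Here we treat every $n$. Call $S$ *positive* if it is real and $S+S^T$ is positive definite. The symplectic leaves of positive matrices are compact. For indecomposable complex $S$ with $n\geq 3$ and $\det(S+S^T)\ne0$ we prove the following.

- The orbit of $S$ is finite or unbounded, or else $S$ is positive and its orbit is dense in its leaf (Theorem 2.6).
- An ergodic invariant probability measure on such matrices is either carried by a finite orbit or is the Liouville measure of a positive leaf (Theorem 3.1).
- On every positive leaf the action has a spectral gap (Theorem 3.2). Random analytic continuation equidistributes exponentially fast, for all starting points outside a set of positive Hausdorff codimension (Corollary 3.3).

The first two statements hold block by block for decomposable matrices. Thus every bounded orbit closure is a compact symplectic manifold, as orbit closures are homogeneous in Ratner's theory.

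The Poisson bracket is the main tool. The idea of comparing Dehn twists with Hamiltonian circle actions is due to Goldman [Go]; see also [GX, PX, CD]. The use of symbols to pass from spectral questions to the dynamics on the cotangent bundle is close to [DD].

We do not treat the case $\det(S+S^T)=0$, and we do not list the finite orbits. We also leave open whether the random walk equidistributes from every point with an infinite orbit.

Section 1 describes the twists, their flows and the positive leaves. Section 2 deals with compact invariant sets. Section 3 contains the classification of measures and the spectral gap.

### 0.1 Basic notations

Let $\mathcal S$ be the space of complex upper triangular $n\times n$ matrices with unit diagonal. Put $s_{ji}=s_{ij}$ for $i<j$, and
$$G=S+S^T,\qquad \mathcal S^\times=\{\det G\ne0\}.$$
We regard $G$ as the Gram matrix of a basis $e_1,\dots,e_n$ of a space $E$ with a symmetric bilinear form, so that $(e_i,e_i)=2$. If $S$ is real we take $E$ real. Let $r_ix=x-(x,e_i)e_i$. By the Coxeter identity,
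$$C=r_1r_2\cdots r_n\quad\text{has the matrix}\quad -S^{-1}S^T. \tag{0.1}$$
In particular $\det(1-C)=\det G$.

The *blocks* of $S$ are the connected components of the graph on $\{1,\dots,n\}$ with edges $\{i,j\}$ for $s_{ij}\ne0$. The matrix is *indecomposable* if it has one block.

The generator $\sigma_i$ of the braid group acts by
$$(e_i,e_{i+1})\mapsto(r_ie_{i+1},\,e_i). \tag{0.2}$$
It preserves $C$, $\det G$ and positivity. It carries blocks to blocks, up to the transposition $(i,i+1)$.

We omit the factor $i\pi/2$ from the bracket of [U]:
$$
\begin{aligned}
\{s_{ik},s_{il}\}&=2s_{kl}-s_{ik}s_{il} && i<k<l,\\
\{s_{ik},s_{jk}\}&=2s_{ij}-s_{ik}s_{jk} && i<j<k,\\
\{s_{ik},s_{kl}\}&=s_{ik}s_{kl}-2s_{il} && i<k<l,\\
\{s_{ik},s_{jl}\}&=2(s_{ij}s_{kl}-s_{il}s_{jk}) && i<j<k<l,\\
\{s_{ik},s_{jl}\}&=0 && i<k<j<l\ \text{ or }\ i<j<l<k.
\end{aligned}\tag{0.3}
$$
By [U, Theorem 3.2], this is a Poisson bracket, it is invariant under the braid group, and the coefficients of the characteristic polynomial of $S^{-1}S^T$ are Casimirs. For three distinct indices in any order, (0.3) gives
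$$\{s_{ij},s_{ik}\}=\pm(2s_{jk}-s_{ij}s_{ik}). \tag{0.4}$$

The letters $a,b$ denote pairs $\{i,j\}$ of distinct indices, and $X_a=\{s_a,\cdot\,\}$. By a *leaf* we mean a symplectic leaf of the bracket on real matrices. It is a connected, real analytic, immersed submanifold whose tangent spaces are spanned by the $X_a$. Any two of its points are joined by finitely many trajectories of the $X_a$.

## 1. Twists and their flows

### 1.1 The twists

For $a=\{i,j\}$ with $i<j$ put $\beta_a=\sigma_{j-2}\cdots\sigma_i$, which is the identity if $j=i+1$. It transforms the basis into
$$(e_1,\dots,e_{i-1},\ r_ie_{i+1},\dots,r_ie_{j-1},\ e_i,e_j,\dots,e_n). \tag{1.1}$$
Hence $s_a=s_{j-1,j}\circ\beta_a$. The *twists*
$$T_a=\beta_a^{-1}\sigma_{j-1}^2\beta_a$$
are Artin's generators of $P_n$. Since $\beta_a$ is a polynomial Poisson automorphism, statements about $T_a$ and $X_a$ reduce to the case of adjacent indices.

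Let $a=\{i,i+1\}$ and $s=s_a$, and put $v_k=(s_{ik},s_{i+1,k})^T$ for $k\notin a$. By (0.2) and (0.3), both $T_a$ and $X_a$ preserve $s$ and the entries with no index in $a$. They act on each $v_k$ by the matrices
$$M=\begin{pmatrix}1-s^2&s\\-s&1\end{pmatrix},\qquad N=\begin{pmatrix}-s&2\\-2&s\end{pmatrix}\tag{1.2}$$
respectively.

**Lemma 1.1:** *Let $n\ge3$ and $S\in\mathcal S^\times$. Suppose that $T_a^kS$ has a bounded subsequence as $k\to+\infty$, and also as $k\to-\infty$. Then $s_a\ne\pm2$. If $S$ is indecomposable, then $s_a\in(-2,2)$.*

**Proof:** We may assume $a=\{i,i+1\}$. If $s=\pm2$, then $-M$ is a nontrivial unipotent matrix. So every $v_k$ lies on its eigenline, that is, $s_{ik}=\pm s_{i+1,k}$. Then $e_i\mp e_{i+1}$ is orthogonal to the whole basis, which contradicts $\det G\neq0$.

If $s\notin[-2,2]$, then $\det M=1$ and $\operatorname{Tr}M=2-s^2\notin[-2,2]$. So $M$ has no eigenvalue of modulus one. Then all $v_k$ vanish, and $S$ is decomposable. Q.E.D.

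### 1.2 The flows

On the set of real matrices with $|s_a|<2$ write $s_a=2\cos\theta_a$, with $0<\theta_a<\pi$. Let $R_a^t$ be the flow of $X_a/(2\sin\theta_a)$, which is the Hamiltonian vector field of $-\theta_a$.

**Lemma 1.2:** *The flow $R_a^t$ is real analytic and $2\pi$-periodic, it preserves $\theta_a$, and*
$$T_aS=R_a^{\,\pi-2\theta_a(S)}S. \tag{1.3}$$
*If $n\ge3$ and $S$ is indecomposable, then $X_a(S)\ne0$.*

**Proof:** For adjacent indices, $J=N/(2\sin\theta_a)$ satisfies $J^2=-1$. By (1.2),
$$e^{(\pi-2\theta_a)J}=1-\tfrac{s^2}2+\tfrac s2N=M.$$
Finally, $N$ is invertible, and some $v_k$ is nonzero if $S$ is indecomposable. Q.E.D.

The field $X_a$ lifts to a vector field $Y_a$ on the set of bases of $E$ with $(e_k,e_k)=2$. For $a=\{i,i+1\}$ we put
$$\dot e_i=2e_{i+1}-se_i,\qquad \dot e_{i+1}=se_{i+1}-2e_i,$$
and keep the other vectors fixed. This is the action on $e_i,e_{i+1}$ of the skew operator $x\mapsto(x,e_i)e_{i+1}-(x,e_{i+1})e_i$. That operator anticommutes with $r_i$ and with $r_{i+1}$, so it commutes with $r_ir_{i+1}$. Hence $Y_a$ preserves $C$.

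For general $a=\{i,j\}$ with $i<j$ we conjugate by $\beta_a$. By (1.1), $Y_{ij}$ preserves $C$, and
$$Y_{ij}e_i=2e_j-s_{ij}e_i,\qquad Y_{ij}e_k=0\quad\text{for }k<i\text{ and for }k>j. \tag{1.4}$$
In particular, the isomorphism class of the pair $(E,C)$ is constant along each leaf.

### 1.3 Positive leaves

**Lemma 1.3:** *The leaf $L$ of a positive matrix is compact. It is a connected component of the set $\Lambda$ of positive matrices for which $C$ has a given characteristic polynomial. Its dimension is that of the conjugacy class of $C$ in $O(n)$. The group $P_n$ preserves $L$ and its normalized Liouville measure $m_L$.*

**Proof:** On $\Lambda$ we have $|s_a|<2$, and $\det G$ is a positive constant. So $\Lambda$ is compact.

Fix a Euclidean space $E$, and let $\mathcal B$ be the manifold of its bases with $(e_k,e_k)=2$. It has dimension $n(n-1)$, and it is a principal $O(n)$-bundle over the set of positive matrices. Consider the map $c:\mathcal B\to O(n)$ given by $c=r_1\cdots r_n$.

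We claim that $c$ is a submersion. After right translation, the image of its differential is the sum of the spaces
$$\mathrm{Ad}(r_1\cdots r_{i-1})\,(1-\mathrm{Ad}\,r_i)\,\mathfrak{so}(n).$$
If $\eta\in\mathfrak{so}(n)$ is orthogonal to all of them, then by induction on $i$ it commutes with every $r_i$. Each $e_i$ is then a real eigenvector of $\eta$, so $\eta=0$.

The fibres of $c$ therefore have dimension $n(n-1)/2$. The fields $Y_a$ are tangent to them, and they are linearly independent. Indeed, suppose $\sum x_{ij}Y_{ij}=0$, and let $i$ be the least index with some $x_{ij}\ne0$, $j>i$. Then (1.4) gives $\sum_{j>i}x_{ij}(2e_j-s_{ij}e_i)=0$, which is impossible. So the $Y_a$ span the tangent spaces of the fibres.

A characteristic polynomial determines a conjugacy class $\mathcal C\subset O(n)$. Thus $\Lambda=c^{-1}(\mathcal C)/O(n)$ is a manifold of dimension $\dim\mathcal C$, and its tangent spaces are spanned by the $X_a$. Its components are therefore leaves. By (1.3) each $T_a$ preserves each of them, and it acts there symplectically. Q.E.D.

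## 2. Compact invariant sets

### 2.1 Circles

We call a nonempty compact set of real matrices in $\mathcal S^\times$ *elliptic* if $|s_a|<2$ on it for all $a$. Throughout sections 2.1 and 2.2, $n\ge3$ and $Z$ is a $P_n$-invariant elliptic set.

**Lemma 2.1:** *Let $p_j\in Z$ converge to $p$, with $s_a(p_j)\ne s_a(p)$. Then for every $t$ there are integers $k_j$ such that $T_a^{k_j}p_j\to R_a^tp$. In particular $R_a^tp\in Z$.*

**Proof:** The angles $\tau_j=\pi-2\theta_a(p_j)$ converge in $\mathbb R/2\pi\mathbb Z$ and differ from their limit. Only finitely many elements of this group have order below a given bound. So the orders of the $\tau_j$, finite or not, tend to infinity. Choose $k_j$ with $k_j\tau_j\to t$, and use (1.3). Q.E.D.

Orbits can accumulate at decomposable matrices, where some flows are trivial. The next lemma shows how to leave these points.

**Lemma 2.2:** *Suppose that $\det G$ is constant on $Z$, and that $Z$ contains infinitely many indecomposable matrices. Then there are an indecomposable $p\in Z$ and a pair $a$ such that $R_a^tp\in Z$ for all $t$.*

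**Proof:** Let $Z'$ be the set of accumulation points of the indecomposable matrices in $Z$. It is nonempty. Choose $p\in Z'$ with the least number of blocks, and choose indecomposable $p_j\to p$ with $p_j\ne p$.

If $p$ is indecomposable, then along a subsequence $s_a(p_j)\neq s_a(p)$ for some $a$, and Lemma 2.1 applies. We show that this is the only possibility.

Suppose that $p$ has several blocks. It is not the identity matrix. Otherwise the $p_j$ would be positive for large $j$ and would have $\det G=2^n$, so they would equal the identity by Hadamard's inequality. Hence $p$ has a block $I$ with at least two elements.

Since the $p_j$ are indecomposable, there are $i\in I$ and $k\notin I$ with $s_{ik}(p_j)\ne0$ along a subsequence, while $s_{ik}(p)=0$. By Lemma 2.1, every point $R^t_{ik}p$ is a limit of indecomposable points of $Z$ at which $s_{ik}\neq0$. So $R^t_{ik}p\in Z'$.

Choose $l\in I\setminus\{i\}$ with $s_{il}(p)\ne0$. At $p$ we have $s_{kl}=0$, and by (0.4)
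$$\{s_{ik},s_{kl}\}=\pm2s_{il}\ne0 .$$
For small $t\ne0$, the nonzero entries of $p$ remain nonzero in $R_{ik}^tp$, and $s_{kl}$ becomes nonzero. So $R^t_{ik}p$ has fewer blocks than $p$, a contradiction. Q.E.D.

### 2.2 Chains of flows

**Lemma 2.3:** *Let $\varphi:\mathbb R^m\to Z$ be a nonconstant map whose image contains an indecomposable matrix. Suppose that $\{s_a,s_b\}\circ\varphi=0$ whenever $s_a\circ\varphi$ is constant and $s_b\circ\varphi$ is not. Then none of the functions $s_a\circ\varphi$ is constant.*

**Proof:** We drop $\varphi$ from the notation. Let $i,j,k$ be distinct, and suppose that $x=s_{ij}$ is constant while $y=s_{ik}$ is not. Put $z=s_{jk}$. By (0.4), $2z=xy$. If $x\ne0$, then $z$ is nonconstant as well, so also $2y=xz$. This gives $(4-x^2)y=0$, which is impossible because $|x|<2$. We conclude:
$$s_{ij}\text{ constant and }s_{ik}\text{ nonconstant}\ \Longrightarrow\ s_{ij}\equiv s_{jk}\equiv0. \tag{2.1}$$

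Let $i$ be an index for which some $s_{ik}$ is nonconstant. Let $I$ consist of $i$ and all such $k$. By (2.1), $s_{jl}\equiv0$ for $l\in I$ and $j\notin I$. Since the image contains an indecomposable matrix, $I=\{1,\dots,n\}$. So all $s_{ik}$ are nonconstant. The same argument now applies with any index in place of $i$. Q.E.D.

Let $p\in Z$ be indecomposable, and suppose that $R_{a_1}^tp\in Z$ for all $t$. A *chain* issuing from $(p,a_1)$ is a sequence of maps
$$\varphi_k(t_1,\dots,t_k)=R_{a_k}^{t_k}\cdots R_{a_1}^{t_1}p,\qquad k=1,\dots,m,$$
such that $s_{a_{k+1}}\circ\varphi_k$ is nonconstant for each $k<m$.

A nonconstant analytic function on $\mathbb R^k$ is nowhere locally constant. By Lemma 2.1 and induction, every $\varphi_k$ is therefore defined and analytic on $\mathbb R^k$, with values in $Z$. It also takes values in the leaf $L$ of $p$.

**Proposition 2.4:** *There is a chain issuing from $(p,a_1)$ such that $\varphi_m:\mathbb R^m\to L$ is a submersion at some point. Moreover $L\subset Z$.*

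**Proof:** Choose a chain for which the maximal rank $r$ of $\varphi=\varphi_m$ is as large as possible. Let $\Omega\subset\mathbb R^m$ be the dense open set where the rank is $r$.

Suppose that $s_b\circ\varphi$ is nonconstant. Then $(t,u)\mapsto R_b^t\varphi(u)$ extends the chain, so its rank is at most $r$. Evaluating at $t=0$ gives
$$X_b(\varphi(u))\in\operatorname{Im}d\varphi_u\qquad\text{for }u\in\Omega. \tag{2.2}$$
If $s_a\circ\varphi$ is constant, it follows that $\{s_b,s_a\}\circ\varphi$ vanishes on $\Omega$, hence everywhere.

The map $\varphi$ is nonconstant by Lemma 1.2. By Lemma 2.3 all $s_b\circ\varphi$ are nonconstant, so (2.2) holds for every $b$. Thus $r=\dim L$.

Let $O$ be the interior of $Z\cap L$ in $L$. We have just shown that it is nonempty. Each $s_b$ is nonconstant on the connected analytic manifold $L$, so it is nowhere locally constant there. By Lemma 2.1, $R_b^tO\subset Z$. This set is open in $L$, so it lies in $O$. Thus $O$ is invariant under all the flows, and $O=L$. Q.E.D.

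### 2.3 Positivity

**Proposition 2.5:** *An elliptic set $K$ that is invariant under all the flows $R_a^t$ contains a positive matrix.*

**Proof:** We use induction on $n$. For $n\le2$, every point of $K$ is positive. Let $n\ge3$. Replacing $K$ by a minimal nonempty closed subset invariant under the flows, we may assume that each leaf in $K$ is dense in $K$.

The operator $A=C+C^{-1}$ is self-adjoint. Consider the function $q=(Ae_1,e_1)/2$ on $K$, and let $\lambda_+$ and $\lambda_-$ be its maximum and minimum. Take a point where $q=\lambda_+$.

By (1.4), the vectors $Y_{1j}e_1$ for $j=2,\dots,n$ span $e_1^\perp$. The flows of the $Y_{1j}$ therefore move $e_1$ over a neighbourhood in the quadric $(x,x)=2$. They keep $C$ fixed, and they keep the Stokes matrix in $K$. So the quadratic form $(Ax,x)-\lambda_+(x,x)$ is nonpositive near $e_1$ and vanishes at $e_1$. A quadratic form with a local maximum is negative semidefinite, so
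$$(Ax,x)\le\lambda_+(x,x)\qquad\text{for all }x\in E.$$

This is a closed condition on the Stokes matrix, and it depends only on $(E,C)$. It therefore holds on the leaf of the chosen point, and hence on all of $K$. The same argument applies to the minimum. At every point of $K$ we obtain
$$\lambda_-(x,x)\le(Ax,x)\le\lambda_+(x,x).$$
If $\lambda_+>\lambda_-$, then $(x,x)\ge0$ for all $x$. The form is nondegenerate, so it is positive definite.

It remains to treat the case where $A$ equals a constant scalar $\lambda$ on $K$. Here $\lambda\neq2$, because $\det(1-C)\ne0$. Define $f$ by $(f,e_1)=1$ and $(f,e_k)=0$ for $k\ge2$. Then $(1-C)f=e_1$, so
$$2=(e_1,e_1)=(2-\lambda)(f,f). \tag{2.3}$$
Thus the form is nondegenerate on $f^\perp=\mathrm{span}(e_2,\dots,e_n)$.

Deleting the first row and column therefore maps $K$ onto an elliptic set of matrices of size $n-1$. This set is invariant under its own flows, by (1.1) and (1.4). By induction, $f^\perp$ is positive definite at some point of $K$.

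If $\lambda<2$, that point is positive by (2.3). If $\lambda>2$, then $C^2-\lambda C+1=0$ has two distinct positive roots different from $1$. Then $E$ is the sum of two totally isotropic eigenspaces of $C$. Each has dimension at most one, since $E$ has a positive definite hyperplane. This contradicts $n\ge3$. Q.E.D.

### 2.4 Orbit closures

We can now prove our first main result.

**Theorem 2.6:** *Let $n\ge3$.*

*1. Let $S\in\mathcal S^\times$ be indecomposable, with an infinite bounded $P_n$-orbit. Then $S$ is positive, and its orbit is dense in its leaf.*

*2. A proper closed $P_n$-invariant subset of a positive leaf contains only finitely many indecomposable matrices.*

*3. If $S\in\mathcal S^\times$ has a bounded orbit, the closure of the orbit is a product over the blocks of $S$. Each factor is a finite orbit or a positive leaf.*

**Proof:** We first show the following. *A compact invariant set $Z\subset\mathcal S^\times$ with constant $\det G$ and infinitely many indecomposable points contains a positive leaf.*

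Replace $Z$ by the closure of its set of indecomposable points. By Lemma 1.1, all $s_a$ lie in $(-2,2)$ at these points, hence in $[-2,2]$ on $Z$. By the same lemma the values $\pm2$ do not occur. So $Z$ is elliptic.

By Lemma 2.2 and Proposition 2.4, $Z$ contains a leaf $L$. Its closure is elliptic, connected and invariant under the flows. The signature of $G$ is constant on this closure, so $L$ is positive by Proposition 2.5.

1. Apply this to the closure $Z$ of the orbit. It consists of real matrices and contains a positive leaf $L$. Positivity is an open condition, invariant under braids, so $S$ is positive. By Lemma 1.3, $Z$ lies in the leaf of $S$. That leaf is therefore $L$, and $Z=L$.

2. A closed invariant subset with infinitely many indecomposable points contains a leaf, so it is the whole leaf.

3. If $e_i$ and $e_{i+1}$ are orthogonal, then $\sigma_i$ simply exchanges them. Hence $T_{ij}$ acts trivially when $i$ and $j$ lie in different blocks. When they lie in the same block, it acts as the corresponding twist of that block and fixes the other blocks. So $P_n$ acts through the full product of the pure braid groups of the blocks. These groups act trivially on blocks of size one or two, and part 1 applies to the others. Q.E.D.

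**Remark:** Let $n\geq3$ and let $S$ be positive and indecomposable. If one of the angles $\theta_a(S)$ is not a rational multiple of $\pi$, then the orbit is infinite by Lemma 1.2, and hence dense. So the orbit is dense for all but countably many such $S$.

## 3. Invariant measures and spectral gap

### 3.1 Invariant measures

We say that $a$ is *irrational* at $p$ if $\theta_a(p)/\pi\notin\mathbb Q$. At such a point, (1.3) and the unique ergodicity of irrational rotations give, for every continuous function $F$,
$$\frac1k\sum_{j<k}F(T_a^jp)\ \longrightarrow\ \frac1{2\pi}\int_0^{2\pi}F(R_a^tp)\,dt .$$
Integrating this formula, we obtain the following fact.

$(*)$ *If $\nu$ is a finite $T_a$-invariant measure on a positive leaf, then its restriction to the set where $a$ is irrational is invariant under the flow $R_a^t$.*

**Theorem 3.1:** *1. The measure $m_L$ is ergodic under $P_n$, for every positive leaf $L$.*

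*2. Let $n\ge3$, and let $\nu$ be an ergodic $P_n$-invariant Borel probability measure on the indecomposable matrices in $\mathcal S^\times$. Then $\nu$ is either the uniform measure on a finite orbit or the measure $m_L$ of a positive leaf.*

*3. Every ergodic invariant probability measure on $\mathcal S^\times$ is a product, over the blocks, of measures of these two kinds.*

**Proof:** 1. Let $F$ be the indicator function of an invariant Borel subset of $L$. If $s_a$ is constant on $L$, then $X_a=0$ on $L$. Otherwise $a$ is irrational almost everywhere, by analyticity. In that case $(*)$, applied to $F\,m_L$, shows that $F$ is invariant under $R_a^t$. In both cases $X_aF=0$ in the sense of distributions. The $X_a$ span $TL$ and $L$ is connected, so $F$ is almost everywhere constant.

2. If $\nu$ has an atom, it is uniform on a finite orbit. Suppose that it has none.

By Poincaré recurrence and Lemma 1.1, almost every point has all $s_a\in(-2,2)$. The group is countable, so the same holds along almost every orbit, and almost every orbit is bounded. Only countably many matrices have no irrational pair, so almost every orbit is infinite by Lemma 1.2. By Theorem 2.6, almost every point is positive. By ergodicity and Lemma 1.3, $\nu$ is carried by a single positive leaf $L$.

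We show that every Borel set $B_0\subset L$ with $\nu(B_0)=1$ has $m_L(B_0)>0$. Let $B_{k+1}$ be the set of $p\in B_k$ such that, for every pair $a$ irrational at $p$, we have $R_a^tp\in B_k$ for almost all $t$. By $(*)$ and Fubini's theorem, $\nu(B_k)=1$ for all $k$. The intersection $B$ of the $B_k$ has full measure and satisfies
$$p\in B,\quad a\text{ irrational at }p\ \Longrightarrow\ R_a^tp\in B\ \text{ for almost all }t. \tag{3.1}$$

Choose an indecomposable $p\in B$ with an irrational pair $a_1$. Take the chain $\varphi_1,\dots,\varphi_m$ given by Proposition 2.4 with $Z=L$. The function $\theta_{a_{k+1}}\circ\varphi_k$ is analytic and nonconstant, so $a_{k+1}$ is irrational at $\varphi_k(u)$ for almost all $u$. By (3.1), Fubini's theorem and induction on $k$, we get $\varphi_m(u)\in B$ for almost all $u\in\mathbb R^m$. But $\varphi_m$ is a submersion on a nonempty open set, and there the preimage of a null set is null. Hence $m_L(B)>0$.

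Now let a Borel set have $m_L$-measure zero. The union of its translates is invariant and still has $m_L$-measure zero. By the last paragraph its $\nu$-measure is not $1$, so by ergodicity it is $0$. Thus $\nu$ is absolutely continuous with respect to $m_L$, and $\nu=m_L$ by part 1.

3. The partition into blocks is invariant, so it is almost everywhere constant. As in the proof of Theorem 2.6, the group then acts as a product of groups on a product of spaces. The marginals of $\nu$ are ergodic, so each is of one of the two kinds.

It remains to see that $\nu$ is the product of its marginals. Fix a Borel set $D$ in the product of all factors but the first. The measure $D_1\mapsto\nu(D_1\times D)$ is invariant under the first group, and it is absolutely continuous with respect to the first marginal. So it is a multiple of that marginal. We conclude by induction on the number of blocks. Q.E.D.

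### 3.2 Spectral gap

Let $L$ be a positive leaf of dimension $d>0$. Let $L^2_0$ be the space of functions in $L^2(L,m_L)$ with mean zero, and let $S^*L$ be the bundle of rays in $T^*L$.

We use two facts from microlocal analysis.

- If $F_k\to0$ weakly in $L^2$, then along a subsequence there is a nonnegative measure $\kappa$ on $S^*L$ such that
$$\langle QF_k,F_k\rangle\to\int\sigma(Q)\,d\kappa$$
for every classical pseudodifferential operator $Q$ of order zero, where $\sigma(Q)$ is the principal symbol [Ge].
- Conjugation by a diffeomorphism preserves this class of operators, and it transforms $\sigma(Q)$ by the induced map of $S^*L$ [H, Theorem 18.1.17].

**Theorem 3.2:** *For every positive leaf $L$ there is an $\varepsilon>0$ such that*
$$\max_a\|F\circ T_a-F\|\ \ge\ \varepsilon\|F\|\qquad\text{for all }F\in L^2_0 .$$

**Proof:** Suppose not. Then there are unit vectors $F_k\in L_0^2$ with $\|F_k\circ T_a-F_k\|\to0$ for all $a$. Every weak limit point of this sequence is invariant and has mean zero, so it vanishes by Theorem 3.1. Hence $F_k\to0$ weakly.

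Let $\kappa$ be a measure as above. Taking $Q=1$ shows that it is a probability measure. Each $T_a$ acts unitarily on $L^2$ and asymptotically fixes $F_k$, so $\kappa$ is invariant under the induced map of $S^*L$. We show that no such measure exists.

Fix $a$, and write $T=T_a$, $R=R_a$ and $\tau=\pi-2\theta_a$. Let $W$ be the generator of $R^t$ on $L$. By averaging, choose a Riemannian metric on $L$ invariant under this circle action. Consider the continuous function
$$h(p,\xi)=\frac{|\xi(W_p)|}{\|\xi\|}$$
on $S^*L$.

By (1.3), $T^kp=R^{k\tau(p)}p$. Thus
$$d_pT^k(v)=d_pR^{k\tau(p)}\bigl(v+k\,d\tau(v)\,W_p\bigr),$$
where the right side uses the differential of the flow at the fixed time $k\tau(p)$. Since $d\tau(W)=0$, the map $T^k$ carries a covector $\xi$ to the image of $\xi-k\,\xi(W_p)\,d\tau_p$ under the isometry $R^{k\tau(p)}$. Therefore
$$h\bigl(T^k(p,\xi)\bigr)=\frac{|\xi(W_p)|}{\|\xi-k\,\xi(W_p)\,d\tau_p\|}. \tag{3.2}$$

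The field $W$ is the Hamiltonian vector field of $\tau/2$ on the symplectic manifold $L$. So $d\tau_p\ne0$ whenever $W_p\neq0$. Hence (3.2) tends to zero at every point of $S^*L$. By invariance and dominated convergence, $\int h\,d\kappa=0$.

This holds for every $a$. So $\kappa$-almost every covector annihilates all the $X_a$. These fields span the tangent space of $L$ at every point, and we have a contradiction. Q.E.D.

Let $\mu$ be a finitely supported probability measure on $P_n$ whose support contains the identity and generates the group. Then $\mu^{*k}*\delta_S$ is the distribution of the Stokes matrix after continuation along $k$ independent random loops. Fix a Riemannian metric on $L$.

**Corollary 3.3:** *There are a number $\rho_1<1$ and a set $\mathcal E\subset L$ of Hausdorff dimension less than $d$ with the following property. For each $S\in L\setminus\mathcal E$ there is a constant $c(S)$ such that*
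$$\Bigl|\int F\,d(\mu^{*k}*\delta_S)-\int F\,dm_L\Bigr|\le c(S)\,\rho_1^{\,k}$$
*for all $k$ and all 1-Lipschitz functions $F$ on $L$.*

**Proof:** Put $PF=\sum_g\mu(g)\,F\circ g$. Suppose that $\|PF_k\|\to1$ for unit vectors $F_k\in L^2_0$. By uniform convexity, and because the support contains the identity, $\|F_k\circ g-F_k\|\to0$ for each $g$ in the support. The same then holds for every $g\in P_n$, which contradicts Theorem 3.2. So $\|P\|\le\rho$ on $L^2_0$ for some $\rho\in(0,1)$.

Let $\ell\ge1$ be a Lipschitz constant for all $g$ in the support. Put $\rho_1=\rho^{1/(2d+2)}$ and $r=\rho_1^k$. Take a partition of unity $\{\psi_j\}$ consisting of $O(r^{-d})$ functions, each $O(1/r)$-Lipschitz and supported in a ball of radius $r$. Set
$$\Phi_k=\sum_j\Bigl|P^k\psi_j-\int\psi_j\,dm_L\Bigr|.$$
The quantity to be estimated is at most $2r+\operatorname{diam}(L)\,\Phi_k(S)$. Moreover
$$\|\Phi_k\|=O(r^{-d}\rho^k),\qquad \operatorname{Lip}\Phi_k=O(r^{-d-1}\ell^k).$$

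Let $\mathcal E_k=\{\Phi_k>2r\}$ and $\gamma=\rho_1^{d+2}/\ell<1$. For a small constant $c_0$, the $c_0\gamma^k$-neighbourhood of $\mathcal E_k$ lies in $\{\Phi_k>r\}$. By Chebyshev's inequality, that set has measure
$$O(r^{-2d-2}\rho^{2k})=O(\rho^k).$$
So $\mathcal E_k$ is covered by $O(\rho^k\gamma^{-dk})$ balls of radius $O(\gamma^k)$.

Let $\mathcal E$ be the set of points lying in infinitely many $\mathcal E_k$. Its Hausdorff dimension is at most $d-\log\rho/\log\gamma$, which is less than $d$. Outside $\mathcal E$ we have $\Phi_k\le2\rho_1^k$ for all large $k$. Q.E.D.

**Example 1.** $n=3$. With $x=s_{12}$, $y=s_{13}$, $z=s_{23}$ we have
$$\det G=2\bigl(4-x^2-y^2-z^2+xyz\bigr).$$
The positive leaves of dimension two are the compact components of the surfaces
$$x^2+y^2+z^2-xyz=k,\qquad 0<k<4.$$
On them, Theorems 2.6 and 3.1 recover results of [Go, PX, CL, CDM].

**Example 2.** Let $n\ge3$ be arbitrary. Put $s_{i,i+1}=s$ with $0<s\le1$, and set the other entries above the diagonal equal to zero. This matrix is positive and indecomposable. The eigenvalues $\lambda$ of $C$ are given by
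$$\lambda+\lambda^{-1}+2=4s^2\cos^2\frac{\pi k}{n+1},\qquad k=1,\dots,n,$$
and they are simple. By Lemma 1.3 the leaf has dimension
$$\frac{n(n-1)}2-\Bigl\lfloor\frac n2\Bigr\rfloor .$$

For $s=1$ the vectors $e_i$ are the simple roots of $A_n$, and the orbit is finite. A rational number $s\in(0,1)$ is not an algebraic integer, so it is not of the form $2\cos\pi r$ with $r$ rational. For every such $s$ the orbit is dense in the whole leaf.
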